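\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{example*}{Example}

\newcommand{\IQ}{\mathbf Q}
\newcommand{\IR}{\mathbf R}
\newcommand{\IC}{\mathbf C}
\newcommand{\IZ}{\mathbf Z}
\newcommand{\IE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\LOG}{\operatorname{LOG}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}
\title{Short Vectors in Exterior Powers of the Unit Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The logarithms of the units of a number field form a lattice. This article
gives lower bounds for all non-zero vectors in the exterior powers of this
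lattice, whether or not they are wedge products. The bounds depend on the
field only through its degree.

Bertrand's Conjecture predicts a lower bound for the Euclidean norm that does
not depend on the field at all. We prove its analog for the $\ell^p$-norm for
every $p<2$. The analog is false for every $p>2$. At $p=2$ we miss the
conjecture by a power of the logarithm of the degree, and we remove this
factor only under additional hypotheses. The appendix concerns $S$-units.

\section{Earlier Work on Covolumes of Groups of Units}
\label{sec:history}

Let $K$ be a number field of degree $d$ and let $\cA$ be its set of infinite
places. For a unit $\alpha$ of $K$ we set
\[
 \LOG(\alpha)=(e_v\log|\alpha|_v)_{v\in\cA}\in\IR^{\cA},
\]
where $e_v=1$ for real $v$ and $e_v=2$ for complex $v$. These vectors make up
the \emph{unit lattice} $\Lambda_K$. If $\omega\in\ext{j}\IR^{\cA}$, then
$\|\omega\|_p$ is the $\ell^p$-norm of its coordinates in the standard basis.
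We call $\omega$ \emph{decomposable} if it is the wedge product of $j$
vectors. For a sublattice $E\subset\Lambda_K$ with basis $b_1,\dots,b_r$ we
write
\[
 V_p(E)=\|b_1\wedge\cdots\wedge b_r\|_p .
\]
Thus $V_2(E)$ is the covolume of $E$.

The two extreme ranks are classical. Lehmer's question asks whether $V_1(E)$
has an absolute positive lower bound in rank one. In maximal rank, $V_1$ and
$V_2$ are multiples of the regulator, and Zimmert \cite{Zimmert} showed that
the regulator grows at least exponentially in $d$.

In 1997, Bertrand \cite{Bertrand} asked whether covolumes are bounded from
below in each fixed rank $j\ge 2$. Chinburg, Friedman, Rodriguez-Villegas,
and Sundstrom \cite{CFRS} discuss the following form of his question, in
which $\omega$ need not be decomposable.

\begin{conjecture*}[Bertrand]
For each $j\ge 2$ there is $c_j>0$ such that $\|\omega\|_2\ge c_j$ for every
number field $K$ and every non-zero $\omega\in\ext{j}\Lambda_K$.
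\end{conjecture*}

Two years later, Amoroso and David extended Dobrowolski's Theorem
\cite{Dobrowolski} to several numbers. Here and below $h$ is the absolute
logarithmic Weil height.

\begin{theorem}[Amoroso and David \cite{AD}]
\label{thm:AD}
For each $n\ge1$ there are $c(n)>0$ and $\kappa(n)>0$ such that
\[
 h(\alpha_1)\cdots h(\alpha_n)\ge \frac{c(n)}{d\,(\log 3d)^{\kappa(n)}}
\]
for all multiplicatively independent $\alpha_1,\dots,\alpha_n$ in a number
field of degree $d$.
\end{theorem}

They deduced the conjecture for decomposable $\omega$ when $j\ge3$. For
decomposable $\omega$ and $j=2$ their theorem gives it up to a power of
$\log 3d$. There is no room to spare in this last case.

\begin{example*}
Let $N\ge1$, let $\alpha_1=(1+\sqrt2)^{1/N}$ and $\alpha_2=(2+\sqrt3)^{1/N}$,
and let $K=\IQ(\alpha_1,\alpha_2)$. Then $d\le 4N^2$, and $d$ tends to
infinity with $N$ by Northcott's Theorem. The two units are multiplicatively
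independent. The coordinates of $\LOG(\alpha_i)$ have modulus at most $3/N$.
So those of $\omega=\LOG(\alpha_1)\wedge\LOG(\alpha_2)$ have modulus at most
$18/N^2\le 72/d$, and
\begin{equation}
\label{eq:example}
 0<\|\omega\|_p\le 72\,d^{2/p-1}.
\end{equation}
The right-hand side tends to $0$ if $p>2$.
\end{example*}

Rodriguez Villegas conjectured that $\|\omega\|_1\ge c_0c_1^{\,j}$ with
absolute constants $c_0>0$ and $c_1>1$, see \cite{CFRS}. That paper builds on
work of Friedman and Skoruppa \cite{FS}. It proves the inequality for groups
that contain the relative units of an extension of large degree. Further
cases are due to Amoroso and David \cite{AD2}. Vaaler \cite{Vaaler} and
Akhtari and Vaaler \cite{AV} compared $V_1(E)$ with products of heights.

An element of $\ext{j}\Lambda_K$ that is not decomposable can involve the
whole lattice, even if $j=2$. Bertrand's Conjecture therefore leads to
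sublattices whose rank is comparable to $d$. The covolume of such a
sublattice can be bounded by counting its points, for instance with the
following theorem.

\begin{theorem}[Loher and Masser \cite{LM}]
\label{thm:LM}
A number field of degree $d\ge2$ contains at most $68(d\log d)e^{2dH}$
elements of height at most $H$.
\end{theorem}

For a sublattice of rank $r\ge\log d$ this leads to
$V_2(E)\ge(cr/d)^{r/2}$ with $c>0$ absolute. The loss of a power of $d/r$
comes from the fact that the exponent $2dH$ is linear in $H$.

\section{A Lower Bound in All Exterior Powers}
\label{sec:results}

Our main result is the following inequality.

\begin{theorem}
\label{thm:main}
There are absolute constants $C$ and $\kappa$ with the following property.
Let $K$ be a number field of degree $d$, let $j\ge2$, and let $1\le p\le2$.
Every non-zero $\omega\in\ext{j}\Lambda_K$ satisfies
\[
 \|\omega\|_p\ge \frac{d^{2/p-1}}{\bigl(Cj(\log 3d)^{\kappa}\bigr)^{j-1}} .
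\]
\end{theorem}

By (\ref{eq:example}), the exponent $2/p-1$ is optimal for every $p$ when
$j=2$. It is positive precisely when $p<2$. So we obtain the following
corollary.

\begin{corollary}
\label{cor:lp}
Let $1\le p<2$ and $j\ge2$. There is $c(j,p)>0$ such that
$\|\omega\|_p\ge c(j,p)$ for every number field $K$ and every non-zero
$\omega\in\ext{j}\Lambda_K$. No such constant exists if $p>2$ and $j=2$.
\end{corollary}

For the Euclidean norm we can often do better than Theorem \ref{thm:main}.
Let $\lambda(K)$ be the least Euclidean length of a non-zero vector in
$\Lambda_K$.

\begin{theorem}
\label{thm:euclid}
There are absolute positive constants $c$, $C$, and $\kappa$ such that the
following statements hold for every number field $K$ of degree $d$.
\begin{enumerate}
\item[(i)] If $\omega\in\ext{2}\Lambda_K$ is not decomposable, then
\[
 \|\omega\|_2\ge c\,d^{1/8}(\log 3d)^{-1/2}.
\]
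\item[(ii)] If $j\ge3$ and $\omega\in\ext{j}\Lambda_K$ is non-zero, then
\[
 \|\omega\|_2\ge
 \frac{\min\{d^{1/8},\ d^{1/4}\lambda(K)^{1/2}\}}
      {\bigl(Cj(\log 3d)^{\kappa}\bigr)^{j-1}} .
\]
\end{enumerate}
\end{theorem}

Two cases of Bertrand's Conjecture remain open. The first is that of a wedge
product of two units. The second is that of $j\ge 3$ in fields where
$d^{1/2}\lambda(K)$ is smaller than a power of $\log 3d$ depending on $j$.
Such a field contains a unit of infinite order whose height is within a
logarithmic factor of $1/d$. In both cases Theorem \ref{thm:main} gives the
conjecture up to a power of $\log 3d$.

Both theorems rest on a covolume bound that is uniform in the rank.

\begin{theorem}
\label{thm:covol}
There is an absolute constant $c>0$ with the following property. Let $K$ be a
number field of degree $d$, let $E\subset\Lambda_K$ be a sublattice of rank
$r\ge3$, and let $1\le p\le 2$. Then
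\[
 V_p(E)\ge
 \left(\frac{c\,(d/r)^{1/p-1/2}}{\sqrt{\log(ed/r)}}\right)^{r}.
\]
\end{theorem}

For $p=2$ the power of $d/r$ lost at the end of Section \ref{sec:history} has
become a logarithm. This improvement comes from a counting theorem whose
exponent is essentially quadratic in the height.

\begin{theorem}
\label{thm:count}
Let $K$ be a number field of degree $d$ and let $0<H\le1/27$. Then
\[
 \#\{\alpha\in K^\times;\ h(\alpha)\le H\}\le H^{-6-3000\,dH^2}.
\]
\end{theorem}

The argument has four parts, which we now describe informally.

{\bf Step I:} We attach to two elements of $K$ the logarithmic interaction of
their conjugates. This is a positive definite kernel. By the product formula
it is at most $3dH$ off the diagonal. Positive definiteness forces its moment
of order $2k$ to be at least of size $(ckd)^k$. Once $k$ exceeds a multiple
of $dH^2$, only the diagonal can account for this. So the diagonal carries
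substantial mass and the set is small. This is done in Section
\ref{sec:count}.

{\bf Step II:} A sublattice of small covolume has many points of small
height. In Section \ref{sec:covol} we compare their number with Step I. Ranks
below $\log d$ are handled by Theorem \ref{thm:AD}.

{\bf Step III:} Step II shows that $\Lambda_K$ has no dense sublattice apart
from at most one line. The Reverse Minkowski Theorem of Regev and
Stephens-Davidowitz then provides a random integral linear form that is small
in every direction. Contracting with it lowers $j$ by one and increases the
norm only by a logarithmic factor. This is the content of Section
\ref{sec:contract}.

{\bf Step IV:} We arrive at $j=2$. The last non-zero divided power of a
$2$-form is decomposable, so Step II applies to it. In Section
\ref{sec:proofs} the factorial in the divided power cancels the dependence on
$r$ in Theorem \ref{thm:covol}. This gives the optimal power of $d$.

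\section{Notation}
\label{sec:notation}

\subsection{Constants and Heights}
From now on $K$ is a number field of degree $d$. We abbreviate
$\Lambda=\Lambda_K$ and $\cL=\log 3d\ge1$. The symbols $c_1,c_2,\dots$ and
$C_1$ and $\kappa_1,\kappa_2,\dots$ denote positive absolute constants.

A sum over $\sigma$ runs over the $d$ embeddings $K\to\IC$. For a finite
place $v$ we let $|\cdot|_v$ extend the usual $p$-adic absolute value, and we
let $e_v$ be the local degree. If $\log^+t=\max\{0,\log t\}$, then
\[
 d\,h(\alpha)=\sum_\sigma\log^+|\sigma\alpha|
 +\sum_{v\text{ finite}}e_v\log^+|\alpha|_v .
\]
Since $h(\alpha^{-1})=h(\alpha)$ for $\alpha\in K^\times$, we have
\begin{equation}
\label{eq:abslog}
 \sum_\sigma\bigl|\log|\sigma\alpha|\bigr|\le 2d\,h(\alpha).
\end{equation}
If $\alpha$ is a unit, then
\begin{equation}
\label{eq:l1height}
 \|\LOG(\alpha)\|_1=2d\,h(\alpha).
\end{equation}

\subsection{Exterior Powers}
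The coordinates of $\omega\in\ext{j}\IR^{\cA}$ are written $\omega_I$, where
$I\subset\cA$ has $j$ elements. There are at most $\binom dj\le(ed/j)^j$ of
them. So H\"older's inequality gives
\begin{equation}
\label{eq:holder}
 \|\omega\|_p\ge\binom dj^{1/p-1}\|\omega\|_1
 \ge\left(\frac{j}{ed}\right)^{j(1-1/p)}\|\omega\|_1 .
\end{equation}
The triangle inequality gives
$\|\omega\wedge\eta\|_1\le\|\omega\|_1\|\eta\|_1$.

We write $\langle\cdot,\cdot\rangle$ for the standard inner product on
$\IR^{\cA}$. Contraction with $\xi\in\IR^{\cA}$ is the linear map given by
\[
 \iota_\xi(x_1\wedge\cdots\wedge x_j)
 =\sum_{i=1}^j(-1)^{i-1}\langle\xi,x_i\rangle\,
 x_1\wedge\cdots\wedge\widehat{x_i}\wedge\cdots\wedge x_j .
\]
If $\langle\xi,\Lambda\rangle\subset\IZ$, then $\iota_\xi$ maps
$\ext{j}\Lambda$ to $\ext{j-1}\Lambda$. In coordinates,
\begin{equation}
\label{eq:contraction}
 (\iota_\xi\omega)_J=\sum_{v\notin J}\pm\,\xi_v\,\omega_{J\cup\{v\}},
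\end{equation}
where the signs depend only on $v$ and $J$.

A lattice $M\subset\IR^{\cA}$ need not have full rank. Its dual $M^*$
consists of all $\xi$ in the real span of $M$ with
$\langle\xi,M\rangle\subset\IZ$.

\section{Counting Elements of Small Height}
\label{sec:count}

We now prove Theorem \ref{thm:count}. Positivity of the logarithmic energy is
a familiar tool in the study of small points, see Favre and Rivera-Letelier
\cite{FRL}. Bounding the size of a set by higher moments of a positive
definite kernel is an idea from coding theory that goes back to Sidel'nikov
\cite{Sidelnikov} and Welch \cite{Welch}. Our exponent has the same shape as
the bound of McEliece, Rodemich, Rumsey, and Welch \cite{MRRW} for binary
codes of relative distance close to $1/2$.

Let $0<H\le1/27$. Let $A\subset K^\times$ be a set of $N\ge 1$ elements of
height at most $H$. For $a\in\IC^\times$ we put $a^*=a$ if $|a|\le1$ and
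$a^*=1/\overline a$ otherwise. For $\alpha,\beta\in A$ we define
\[
 w_\sigma(\alpha)=e^{-H}(\sigma\alpha)^*
 \quad\text{and}\quad
 X(\alpha,\beta)=-\sum_\sigma
 \log\bigl|1-w_\sigma(\alpha)\overline{w_\sigma(\beta)}\bigr| .
\]
In this section $\IE$ denotes the mean over $A\times A$.

\begin{lemma}
\label{lem:upper}
Let $\alpha,\beta\in A$. Then $X(\alpha,\alpha)\le d\log(1/H)$. If
$\alpha\ne\beta$, then $X(\alpha,\beta)\le3dH$.
\end{lemma}
\begin{proof}
The first claim holds because
$1-|w_\sigma(\alpha)|^2\ge1-e^{-2H}\ge H$.

For $a,b\in\IC^\times$ we have
\begin{equation}
\label{eq:reflect}
 |1-a^*\overline{b^*}|\ge\frac{|a-b|}{\max\{1,|a|\}\max\{1,|b|\}} .
\end{equation}
This is an equality if exactly one of $a,b$ lies in the closed unit disc. In
the other cases it follows from
\[
 |1-a\overline b|^2-|a-b|^2=(1-|a|^2)(1-|b|^2)\ge0 .
\]
If $|z|\le1$ and $0<t\le1$, then
\[
 |1-tz|^2-t|1-z|^2=(1-t)(1-t|z|^2)\ge0 .
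\]
We take $t=e^{-2H}$ and combine this with (\ref{eq:reflect}) to find
\[
 X(\alpha,\beta)\le dH+\sum_\sigma
 \bigl(\log^+|\sigma\alpha|+\log^+|\sigma\beta|
 -\log|\sigma(\alpha-\beta)|\bigr).
\]
The product formula and the ultrametric inequality give
\[
 -\sum_\sigma\log|\sigma(\alpha-\beta)|
 \le\sum_{v\text{ finite}}e_v\bigl(\log^+|\alpha|_v+\log^+|\beta|_v\bigr).
\]
Hence $X(\alpha,\beta)\le dH+dh(\alpha)+dh(\beta)\le3dH$.
\end{proof}

\begin{lemma}
\label{lem:moments}
We have $\IE X^n\ge0$ for all integers $n\ge0$. If $1\le k\le d$, then
\[
 \IE X^{2k}\ge(e^{-3}kd)^k .
\]
\end{lemma}
\begin{proof}
As $|w_\sigma|\le e^{-H}$, there is an absolutely convergent expansion
\[
 X(\alpha,\beta)=\sum_\sigma\sum_{l\ge1}\frac1{2l}
 \left(w_\sigma(\alpha)^l\,\overline{w_\sigma(\beta)}^{\,l}
 +\overline{w_\sigma(\alpha)}^{\,l}\,w_\sigma(\beta)^l\right).
\]
We write it as $\sum_i a_i\varphi_i(\alpha)\overline{\varphi_i(\beta)}$. The
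index is $i=(\sigma,l,\pm)$, the coefficient is $a_i=1/(2l)$, and $\varphi_i$
is $w_\sigma^l$ or its complex conjugate according to the sign. Then
\begin{equation}
\label{eq:expand}
 \IE X^n=\sum_{i_1,\dots,i_n}a_{i_1}\cdots a_{i_n}
 \left|\frac1N\sum_{\alpha\in A}
 \varphi_{i_1}(\alpha)\cdots\varphi_{i_n}(\alpha)\right|^2 .
\end{equation}
Every term is non-negative, which proves the first claim.

Now let $n=2k$. For a set $S$ of $k$ embeddings we put
$P_S(\alpha)=\prod_{\sigma\in S}|w_\sigma(\alpha)|^2$. For each $S$ we keep
in (\ref{eq:expand}) the $(2k)!$ orderings of the indices $(\sigma,1,\pm)$
with $\sigma\in S$. We discard all other terms and obtain
\[
 \IE X^{2k}\ge\frac{(2k)!}{4^k}\sum_S
 \left(\frac1N\sum_{\alpha\in A}P_S(\alpha)\right)^2 .
\]
We have $\log|w_\sigma(\alpha)|=-H-\bigl|\log|\sigma\alpha|\bigr|$. By
(\ref{eq:abslog}), the mean of $\log P_S(\alpha)$ over all $S$ is at least
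$-6kH$ for each $\alpha$. The Cauchy--Schwarz inequality and the inequality
between the arithmetic and geometric means now yield
\[
 \IE X^{2k}\ge\frac{(2k)!}{4^k}\binom dk e^{-12kH}.
\]
The lemma follows from $(2k)!\ge(2k/e)^{2k}$, from $\binom dk\ge(d/k)^k$, and
from $12H\le1$.
\end{proof}

Lemma \ref{lem:upper} bounds $X$ from above only, so we must use an odd
moment. Adding a constant to $X$ makes the even moments contribute to it.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $m=3dH$ and let $k$ be the least integer with $k\ge724\,dH^2$. Then
$1\le k\le d$, as $724<27^2$. Since $724>36e^3$, we have
$e^{-3}kd\ge(2m)^2$. We expand by the binomial theorem and apply Lemma
\ref{lem:moments} to get
\[
 \IE(X+m)^{2k+1}\ge(2k+1)\,m\,\IE X^{2k}\ge3m(2m)^{2k}.
\]
The function $t\mapsto t^{2k+1}$ increases on $\IR$, and the diagonal has
mass $1/N$ in $A\times A$. So Lemma \ref{lem:upper} gives
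\[
 \IE(X+m)^{2k+1}\le(2m)^{2k+1}+\frac{(m+d\log(1/H))^{2k+1}}{N}.
\]
On comparing the two bounds we see that the last fraction is at least
$m(2m)^{2k}\ge m^{2k+1}$. Therefore
\[
 N\le\left(1+\frac{\log(1/H)}{3H}\right)^{2k+1}\le H^{-4k-2}.
\]
Finally, $4k+2\le2896\,dH^2+6$.
\end{proof}

\section{Covolumes of Sublattices}
\label{sec:covol}

Let $E\subset\Lambda$ be a sublattice with basis $b_1,\dots,b_r$. We consider
the symmetric convex body
\[
 B=\{y\in\IR^r;\ \|y_1b_1+\cdots+y_rb_r\|_1\le1\}.
\]
The next lemma, and its combination with Minkowski's Second Theorem, follow
Vaaler \cite{Vaaler} and Akhtari and Vaaler \cite{AV}.

\begin{lemma}
\label{lem:volume}
We have $\vol(B)\ge 2^r/(r!\,V_1(E))$.
\end{lemma}
\begin{proof}
For $v\in\cA$ let $z_v\in\IR^r$ consist of the $v$-th coordinates of
$b_1,\dots,b_r$. Then $B$ is the polar body of the zonotope
$Z=\sum_v[-z_v,z_v]$. The volume of $Z$ is $2^r$ times the sum of the
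absolute values of the determinants of all $r$-element subfamilies of
$(z_v)_v$. So $\vol(Z)=2^rV_1(E)$. Reisner \cite{Reisner} proved that the
product of the volumes of a symmetric zonoid in $\IR^r$ and of its polar is
at least $4^r/r!$.
\end{proof}

\subsection{Small Rank}

\begin{lemma}
\label{lem:small}
\begin{enumerate}
\item[(i)] If $r\in\{2,3\}$, then
\[
 V_1(E)\ge c_1d^{\,r-1}\cL^{-\kappa_1}
 \quad\text{and}\quad
 V_2(E)\ge c_1d^{\,r/2-1}\cL^{-\kappa_1}.
\]
\item[(ii)] If $r\ge3$, then
\[
 V_1(E)\ge(c_2d^{5/8}/r)^r
 \quad\text{and}\quad
 V_2(E)\ge(c_2d^{1/8}/\sqrt r)^r .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Minkowski's Second Theorem to $B$ and $\IZ^r$. By Lemma
\ref{lem:volume} and (\ref{eq:l1height}) there are multiplicatively
independent units $\alpha_1,\dots,\alpha_r$ with
$h(\alpha_1)\le\cdots\le h(\alpha_r)$ and
\[
 (2d)^r\,h(\alpha_1)\cdots h(\alpha_r)\le r!\,V_1(E).
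\]
Theorem \ref{thm:AD} with $n=r$ gives the bound for $V_1$ in (i).

Suppose $r\ge3$. Theorem \ref{thm:AD} with $n=3$ gives
$h(\alpha_1)h(\alpha_2)h(\alpha_3)\ge(c_3d^{-3/8})^3$. In particular,
$h(\alpha_i)\ge c_3d^{-3/8}$ for $i\ge3$. So the product of all $r$ heights
is at least $(c_3d^{-3/8})^r$. As $r!\le r^r$, we get the bound for $V_1$ in
(ii).

The bounds for $V_2$ follow from (\ref{eq:holder}) after decreasing $c_2$.
\end{proof}

\subsection{Large Rank}

\begin{proof}[Proof of Theorem \ref{thm:covol}]
By (\ref{eq:holder}) it suffices to treat $p=1$. Let $L=\log(ed/r)$. We have
$L\ge1$ because $r\le d$.

If $r\le L$, then $d^{5/8}/r\ge\sqrt{d/(rL)}$. In this case the theorem
follows from Lemma \ref{lem:small}(ii).

So we assume $r>L$ and set
\[
 H=\frac1{27}\sqrt{\frac r{dL}}\le\frac1{27}.
\]
Then
\[
 \log(1/H)=\log27+\tfrac12(L-1)+\tfrac12\log L\le4L .
\]
By Theorem \ref{thm:count}, the number of elements of $K^\times$ of height at
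most $H$ does not exceed
\begin{equation}
\label{eq:fewpoints}
 \exp\left(4L\left(6+\frac{3000\,r}{729\,L}\right)\right)
 \le e^{24L+17r}\le e^{41r}.
\end{equation}

On the other hand, some translate of $dH\cdot B$ contains at least
$(dH)^r\vol(B)$ points of $\IZ^r$, as we see by averaging over all
translates. We subtract one of these points from all of them and get equally
many points of $\IZ^r$ in $2dH\cdot B$. By (\ref{eq:l1height}) they
correspond to distinct units of height at most $H$. Lemma \ref{lem:volume}
and (\ref{eq:fewpoints}) now give
\[
 V_1(E)\ge e^{-41r}\frac{(2dH)^r}{r!}
 \ge\left(\frac{2e^{-41}}{27}\sqrt{\frac d{rL}}\right)^r . \qedhere
\]
\end{proof}

We have $\log(ed/r)\le\cL$. So by Theorem \ref{thm:covol} and Lemma
\ref{lem:small}(i) there is a number $\gamma=c_4\cL^{-\kappa_2}\le1$ with
\begin{equation}
\label{eq:slope}
 V_2(E)\ge\gamma^{\,r}
 \quad\text{for every sublattice $E\subset\Lambda$ of rank $r\ge2$.}
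\end{equation}

\section{Contraction with a Gaussian Linear Form}
\label{sec:contract}

The goal of this section is the following proposition.

\begin{proposition}
\label{prop:contract}
Let $j\ge3$, let $1\le p\le2$, and let $\omega\in\ext{j}\Lambda$ be non-zero.
There are linearly independent $\eta_1,\eta_2\in\ext{j-1}\Lambda$ with
\[
 \|\eta_i\|_p\le C_1\,j\,\cL^{\kappa_3}\|\omega\|_p
 \quad\text{for}\quad i=1,2.
\]
\end{proposition}

\subsection{The Discrete Gaussian}

We need the Reverse Minkowski Theorem.

\begin{theorem}[Regev and Stephens-Davidowitz \cite{RSD}]
\label{thm:RSD}
Let $M$ be a Euclidean lattice of rank $n\ge 1$ all of whose sublattices have
covolume at least $1$. If $t=10(\log n+2)$, then
\[
 \sum_{y\in M}e^{-\pi t^2\|y\|_2^2}\le\frac32 .
\]
\end{theorem}

The use of Poisson summation in the next lemma is due to Banaszczyk
\cite{Banaszczyk}, see also Micciancio and Regev \cite{MR}.

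\begin{lemma}
\label{lem:gauss}
Let $M\subset\IR^{\cA}$ be a lattice of rank $n\ge1$ and let $\delta>0$.
Suppose that each sublattice of $M$ of rank $r$ has covolume at least
$\delta^r$. Set $s=20(\log n+2)/\delta$. Let $\xi$ be a random element of
$M^*$, chosen with probability proportional to $e^{-\pi\|\xi\|_2^2/s^2}$.
\begin{enumerate}
\item[(i)] For all $x\in\IR^{\cA}$ we have
$\IE\langle\xi,x\rangle^2\le s^2\|x\|_2^2$.
\item[(ii)] If $M'\subset M^*$ is a subgroup of rank less than $n$, then
$\xi\notin M'$ with probability at least $1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
To prove (i) we may replace $x$ by its orthogonal projection to the span of
$M$. On this span we consider
\[
 \theta(z)=\sum_{\xi\in M^*}e^{-\pi\|\xi-z\|_2^2/s^2}.
\]
This periodic function has positive Fourier coefficients, so
$\theta(z)\le\theta(0)$. By completing the square we find
\[
 \IE\,e^{\tau\langle\xi,x\rangle}
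 =e^{\tau^2s^2\|x\|_2^2/(4\pi)}\,\frac{\theta(\tau s^2x/(2\pi))}{\theta(0)}
 \le e^{\tau^2s^2\|x\|_2^2/(4\pi)}
\]
for all real $\tau$. The law of $\xi$ is symmetric. So comparing the terms of
order two in $\tau$ gives
$\IE\langle\xi,x\rangle^2\le s^2\|x\|_2^2/(2\pi)$.

For (ii) we choose a primitive vector $y_0\in M$ that is orthogonal to $M'$.
By Poisson summation,
\[
 \IE\,(-1)^{\langle\xi,y_0\rangle}
 =\frac{\sum_{y\in M}e^{-\pi s^2\|y+y_0/2\|_2^2}}
       {\sum_{y\in M}e^{-\pi s^2\|y\|_2^2}}
 \le\sum_{y\in M\smallsetminus\{0\}}e^{-\pi(s/2)^2\|y\|_2^2}.
\]
The inequality holds because the denominator is at least $1$ and the vectors
$2y+y_0$ are distinct and non-zero. Theorem \ref{thm:RSD} applied to
$\delta^{-1}M$ shows that the right-hand side is at most $1/2$. So
$\langle\xi,y_0\rangle$ is odd with probability at least $1/4$. When it is
odd, we have $\xi\notin M'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:contract}}

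The rank of $\Lambda$ is at least $j\ge3$. Inequality (\ref{eq:slope}) says
nothing about rank one, so we first remove a possible short vector.

If $\lambda(K)\ge1$, we set $M=\Lambda$. Otherwise, we fix $u\in\Lambda$ with
$\|u\|_2=\lambda(K)<1$ and let $M$ be the orthogonal projection of $\Lambda$
to $u^\perp$. In this second case, a sublattice of $M$ of rank $r\ge1$ has a
preimage $E\subset\Lambda$ of rank $r+1$. As $u$ is primitive, the sublattice
has covolume
\[
 V_2(E)/\|u\|_2\ge\gamma^{r+1}\ge\gamma^{2r}.
\]
So in both cases Lemma \ref{lem:gauss} applies to $M$ with $\delta=\gamma^2$.
The resulting parameter satisfies $s\le40\,\cL\gamma^{-2}$. Every $\xi\in M^*$
takes integral values on $\Lambda$, hence
$\iota_\xi\omega\in\ext{j-1}\Lambda$.

We claim that $\xi\mapsto\iota_\xi\omega$ has rank at least $2$ on $M^*$. To
see this, expand $\omega$ in a basis $b_1,b_2,\dots$ of $\Lambda$ and let
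$b_1^*,b_2^*,\dots$ be the dual basis. We may assume that
$b_1\wedge\cdots\wedge b_j$ occurs in $\omega$. Let $i,i'\le j$. The wedge
product of $b_1,\dots,b_j$ with $b_i$ omitted occurs in
$\iota_{b_{i'}^*}\omega$ if and only if $i'=i$. So the map has rank at least
$j$ on the span of $\Lambda$. The span of $M^*$ has codimension at most one
in this space, and our claim follows.

Next we bound the norm of a random contraction. Since $p\le2$, formula
(\ref{eq:contraction}) and Lemma \ref{lem:gauss}(i) imply
\[
 \IE\,|(\iota_\xi\omega)_J|^p
 \le\Bigl(s^2\sum_{v\notin J}\omega_{J\cup\{v\}}^2\Bigr)^{p/2}
 \le s^p\sum_{v\notin J}|\omega_{J\cup\{v\}}|^p .
\]
We sum over $J$ and obtain
\begin{equation}
\label{eq:meannorm}
 \IE\,\|\iota_\xi\omega\|_p^p\le j\,s^p\|\omega\|_p^p .
\end{equation}

Let $\eta\in\ext{j-1}\Lambda$ be arbitrary. By our claim, the elements
$\xi\in M^*$ with $\iota_\xi\omega\in\IR\eta$ form a subgroup of less than
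full rank. Its complement has probability at least $1/4$ by Lemma
\ref{lem:gauss}(ii). So by (\ref{eq:meannorm}) there is $\xi\in M^*$ with
\[
 \iota_\xi\omega\notin\IR\eta
 \quad\text{and}\quad
 \|\iota_\xi\omega\|_p\le(4j)^{1/p}s\|\omega\|_p\le4js\|\omega\|_p .
\]
We use this with $\eta=0$ to obtain $\eta_1$, and then with $\eta=\eta_1$ to
obtain $\eta_2$. \qed

\section{Short Vectors}
\label{sec:proofs}

It remains to treat the exterior square.

\begin{lemma}
\label{lem:two}
Let $\omega\in\ext{2}\Lambda$ be non-zero.
\begin{enumerate}
\item[(i)] For all $p\ge1$ we have
$\|\omega\|_p\ge c_5\,d^{2/p-1}\cL^{-\kappa_4}$.
\item[(ii)] If $\omega$ is not decomposable, then
$\|\omega\|_2\ge c_6\,d^{1/8}\cL^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the normal form for alternating integral matrices, we can write
\[
 \omega=\sum_{i=1}^{\rho}n_i\,b_{2i-1}\wedge b_{2i},
\]
where the $n_i$ are positive integers and $b_1,\dots,b_{2\rho}$ are part of a
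basis of $\Lambda$. Let $E$ be the sublattice generated by these $2\rho$
vectors. Then
\begin{equation}
\label{eq:divided}
 \frac{\omega^{\wedge\rho}}{\rho!}
 =n_1\cdots n_\rho\; b_1\wedge\cdots\wedge b_{2\rho},
\end{equation}
and $\omega$ is decomposable if and only if $\rho=1$.

By (\ref{eq:holder}) it is enough to prove (i) for $p=1$. If $\rho=1$, this
is Lemma \ref{lem:small}(i). If $\rho\ge2$, then (\ref{eq:divided}) and
Theorem \ref{thm:covol} give
\[
 \|\omega\|_1^{\rho}\ge\rho!\,V_1(E)
 \ge\left(\frac\rho e\right)^{\rho}
    \left(\frac{c^2d}{2\rho\cL}\right)^{\rho},
\]
with $c$ as in that theorem. So $\|\omega\|_1\ge c^2d/(2e\cL)$, and (i)
follows.

For (ii) we write $\omega=\sum_{i=1}^\rho a_i\,f_{2i-1}\wedge f_{2i}$ with
orthonormal vectors $f_1,\dots,f_{2\rho}$ and with $a_i>0$. By
(\ref{eq:divided}) we have $a_1\cdots a_\rho\ge V_2(E)$. Hence
\[
 \|\omega\|_2=(a_1^2+\cdots+a_\rho^2)^{1/2}
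 \ge\sqrt\rho\;V_2(E)^{1/(2\rho)}\,V_2(E)^{1/(2\rho)} .
\]
The rank $2\rho$ is at least $4$. We bound one factor $V_2(E)^{1/(2\rho)}$
from below by $c_2d^{1/8}/\sqrt{2\rho}$, using Lemma \ref{lem:small}(ii). We
bound the other by $c\,\cL^{-1/2}$, using Theorem \ref{thm:covol}. This
proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Proposition \ref{prop:contract} a total of $j-2$ times. The result
is a non-zero $\eta\in\ext{2}\Lambda$ with
\[
 \|\eta\|_p\le(C_1j\cL^{\kappa_3})^{j-2}\|\omega\|_p .
\]
The theorem follows from Lemma \ref{lem:two}(i) applied to $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Part (i) is Lemma \ref{lem:two}(ii).

For (ii) we again apply Proposition \ref{prop:contract} a total of $j-2$
times, and in the last step we keep both elements. We obtain linearly
independent $\eta_1,\eta_2\in\ext{2}\Lambda$ of Euclidean norm at most
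\[
 T=(C_1j\cL^{\kappa_3})^{j-2}\|\omega\|_2 .
\]
It suffices to show that
\begin{equation}
\label{eq:T}
 T\ge c_7\cL^{-\kappa_5}\min\{d^{1/8},\ d^{1/4}\lambda(K)^{1/2}\}.
\end{equation}

If $\eta_1$ or $\eta_2$ is not decomposable, then (\ref{eq:T}) follows from
part (i). Otherwise, each $\eta_i$ is a non-zero integral multiple of the
wedge product of a basis of a primitive sublattice $E_i\subset\Lambda$ of
rank two. So $V_2(E_i)\le T$. Moreover, $E_1\ne E_2$ because $\eta_1$ and
$\eta_2$ are linearly independent.

Suppose first that $E_1\cap E_2=0$. Then $E_1+E_2$ has rank four and covolume
at most $T^2$. Lemma \ref{lem:small}(ii) gives $T^2\ge(c_2/2)^4d^{1/2}$,
which implies (\ref{eq:T}).

In the remaining case $E_1\cap E_2=\IZ u$ for a primitive vector
$u\in\Lambda$. We complete $u$ to a basis $u,y_i$ of $E_i$. Let $y_i'$ be the
component of $y_i$ orthogonal to $u$. Then
$V_2(E_i)=\|u\|_2\|y_i'\|_2$, and therefore
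\[
 \|u\|_2\,V_2(E_1+E_2)\le\|u\|_2^2\,\|y_1'\|_2\,\|y_2'\|_2\le T^2 .
\]
The lattice $E_1+E_2$ has rank three. So Lemma \ref{lem:small}(i) gives
$T^2\ge c_1\lambda(K)d^{1/2}\cL^{-\kappa_1}$, and (\ref{eq:T}) holds in this
case too.
\end{proof}

\appendix

\section{Groups of $S$-Units}

Theorem \ref{thm:count} counts all elements of small height, integral or not.
For this reason the case $p=1$ of Theorem \ref{thm:covol} is not confined to
units.

Let $S$ be a finite set of places of $K$ that contains $\cA$. For an $S$-unit
$\alpha$ we set $\LOG_S(\alpha)=(e_v\log|\alpha|_v)_{v\in S}$. The product
formula gives $\|\LOG_S(\alpha)\|_1=2d\,h(\alpha)$.

\begin{theorem}
There is an absolute constant $c>0$ with the following property. If
$\alpha_1,\dots,\alpha_r$ are multiplicatively independent $S$-units of $K$
and $3\le r\le d$, then
\[
 \|\LOG_S(\alpha_1)\wedge\cdots\wedge\LOG_S(\alpha_r)\|_1
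 \ge\left(\frac{c\,d}{r\log(ed/r)}\right)^{r/2}.
\]
\end{theorem}
\begin{proof}
The estimates for $V_1$ in Section \ref{sec:covol} used only identity
(\ref{eq:l1height}), the inequality $r\le d$, Lemma \ref{lem:volume}, and
Theorems \ref{thm:AD} and \ref{thm:count}. None of these depends on the
number of places. So the same proof applies with $\cA$ replaced by $S$.
\end{proof}

\end{document}
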